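\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\kb}{\bar\kappa}
\newcommand{\cl}{\mathcal L}

\title{\sc entropy and the topology of hypersurfaces \\ via nested mean curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parskip 8pt
\parindent 0pt
\maketitle

\begin{abstract}
We prove, in every dimension, that a closed connected hypersurface of $\R^{n+1}$ whose entropy is at most that of the cylinder $S^{n-1}\times\R$ is smoothly isotopic to a round sphere. We also find the sharp lower bound on entropy that is forced by nontrivial homology in each degree. The proof studies the region between two nested mean curvature flows, and needs no classification of their singularities.
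\end{abstract}

\section{Introduction}

A family of hypersurfaces in $\R^{n+1}$ moves by mean curvature flow if its normal velocity is its mean curvature vector. By Huisken's monotonicity formula \cite{H1}, the flow never increases the \emph{entropy} of Colding and Minicozzi \cite{CM},
$$\la(M):=\sup_{x_0\in\R^{n+1},\ \tau>0}\ (4\pi\tau)^{-\frac n2}\int_M e^{-\frac{|x-x_0|^2}{4\tau}}\,d\mu .$$
The simplest singularities of the flow are modelled on the round cylinders $S^k\times\R^{n-k}$. Their entropy $\la_k$ depends only on $k$, and Stone \cite{St} showed that
$$2>\la_1>\la_2>\cdots>\sqrt2 .$$
Throughout, $M$ is a smooth, closed, connected, embedded hypersurface, $n\geq2$, and $\Omega$ is the bounded domain that $M$ encloses.

The round sphere has the least entropy of any such $M$. This was proved for self-shrinkers by Colding, Ilmanen, Minicozzi and White \cite{CIMW}, for $n\leq6$ by Bernstein and Wang \cite{BW1}, and in general by Zhu \cite{Z}. The natural next question is whether the inequality $\la(M)\leq\la_k$ forces $M$ to have the topology it would have if its flow could only pinch along necks $S^j\times\R^{n-j}$ with $j>k$. In particular, does $\la(M)\leq\la_{n-1}$ force $M$ to be an unknotted sphere?

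Bernstein and Wang answered the last question positively for $n=2$ and $n=3$ \cite{BW2,BW3,BW4}; see also \cite{CCMS}. Chodosh, Mantoulidis and Schulze \cite{CMS} did so for $n\leq5$, by perturbing away all singularities other than cylinders. In higher dimensions their result is conditional on two hypotheses, one about stable minimal cones and one about eigenvalues of shrinkers. A prediction of Huisken says that such a perturbation is always possible. Despite much progress around it \cite{BK,BL,DHS}, it is, as far as we know, open in high dimensions.

In this paper we leave the unknown singularities where they are. Our starting point is the viewpoint of Sobnack and Topping \cite{ST}, who studied two nested curve shortening flows through the annulus between them and showed that its modulus increases. We consider the region between two nested mean curvature flows and show that, whatever singularities form, its topology is governed by the cylindrical ones.

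\begin{thm}
\label{thm:sphere}
For every $n\geq2$, if $\la(M)\leq\la_{n-1}$ then $M$ is smoothly isotopic to a round sphere.
\end{thm}

This is new for $n\geq6$. We deduce it from the case $k=n-1$ of the following result.

\begin{thm}
\label{thm:main}
Suppose that $1\leq k\leq n-1$ and $\la(M)\leq\la_k$. Let $Z$ be any one of $M$, $\overline\Omega$ and $\R^{n+1}\setminus\Omega$. Then there exist a finite CW complex $K$ of dimension at most $n-k-1$ and a map $Z\to K$ that is split injective on $\pi_i$, and on $H_i$ with any coefficients, for all $i\leq k$.
\end{thm}

\begin{cor}
\label{cor:hom}
If $H_i(M;G)\neq0$ for some $1\leq i\leq n-1$ and some abelian group $G$, then
$$\la(M)>\la_{\max\{i,\,n-i\}}.$$
For no $n$ and $i$ can the constant be increased.
\end{cor}

Hershkovits and White \cite{HW} proved the bound $\la(M)\geq\la_i$, in every dimension, when $M$ is a self-shrinker. Corollary \ref{cor:hom} is the sharp counterpart for arbitrary hypersurfaces.

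The case $k=n-2$ is also of interest. For $n\geq5$ it tells us that $\pi_1(M)$ is free and that $\pi_i(M)=0$ for $2\leq i\leq n-2$. By a theorem of Gadgil and Seshadri \cite{GS}, $M$ is then homeomorphic to a sphere or to a connected sum of copies of $S^{n-1}\times S^1$. Both sides of $M$ have free fundamental group as well.

The analytic heart of the paper is an estimate for a layer of nested flows. If $w$ denotes the distance between neighbouring flows, per unit of the parameter that labels them, then
$$|A|\leq\frac{|H|}{\sqrt{k+1}}+\eta w+C_\eta\qquad\text{for every }\eta>0 .$$
A precise statement is given in Theorem \ref{thm:pinch}. It resembles the cylindrical estimate of Huisken and Sinestrari \cite{HS}, but nothing is assumed about the sign of $H$. The estimate says nothing where $|A|\ll w$, and that is where unknown singularities can hide. However, at such points the level set function is almost constant in time, and a slight tilt of the layer makes them invisible to Morse theory. We do not claim that these singularities are absent, nor that the isotopy in Theorem \ref{thm:sphere} passes through hypersurfaces of low entropy.

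Several ingredients are borrowed. We use the regularisation of Evans and Spruck \cite{ES} and the noncollapsing estimate of Andrews \cite{An}. Lemma \ref{lem:reg}, and the use of the strong maximum principle on a blow-up, follow ideas of Haslhofer and Kleiner \cite{HK} for mean convex flows. Flowing a whole foliation at once is central to \cite{CCMS,CMS}. White \cite{W2} related the type of a singularity to the resulting change of topology in the mean convex case.

\section{The width of a layer of solutions}

Until the last section we assume the strict inequality $\la(M)<\la_k$, where $1\leq k\leq n-1$. Let $d$ be the signed distance to $M$, positive outside $\Omega$, and write $M^s:=\{d=s\}$. We fix $\Lambda<\la_k$ and $a>0$ so that $d$ is smooth where $|d|<7a$ and
$$\sup_{|s|\leq5a}\la(M^s)<\Lambda .$$

Following \cite{ES}, we replace the flows of the hypersurfaces $M^s$ by a single smooth flow in one more dimension. Set $m:=n+1$ and write points of $\R^{m+1}$ as $p=(x,z)\in\R^m\times\R$. For $\ep\in(0,1)$, choose a smooth function $f_\ep:\R\to\R$ such that
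\begin{itemize}
\item $0\leq f_\ep'\leq1/\ep$, and $f_\ep(s)=s/\ep$ for $|s|\leq5a$;
\item $f_\ep$ is locally constant for $|s|\geq6a$;
\item the graph of $f_\ep$ has curvature bounded independently of $\ep$.
\end{itemize}
This amounts to rounding off two corners with arcs of length $a$.

Let $N_0$ be the graph of $f_\ep\circ d$. It consists of a long, almost vertical tube, a cap at the bottom and a horizontal end at the top. By Ecker and Huisken \cite{EH}, it evolves under mean curvature flow for all time as an entire graph
$$N_t=\{(x,z):z=u(x,t)/\ep\}.$$
All derivatives of $u$ are bounded, by constants depending on $\ep$. We write $N$ for the space-time track and regard $u=\ep z$ as a function on $N$ too. Unless we say otherwise, constants do not depend on $\ep$.

Let $\nu$ be the upward unit normal. We sign the second fundamental form $A$ so that the mean curvature vector is $H\nu$. The vertical translates of $N_t$ are the level sets of $u-\ep z$. The infinitesimal distance between neighbouring ones is the \emph{width}
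$$w:=\frac{\langle\nu,\partial_z\rangle}{\ep}=\frac1{\sqrt{|Du|^2+\ep^2}},$$
where $D$ denotes differentiation in $x$. We have
\begin{equation}
\label{eq:dict}
H=u_t\,w,\qquad\text{and}\qquad A=w\,D^2u\quad\text{wherever }Du=0 .
\end{equation}
Whenever we dilate the flow by a factor $1/r$ we multiply $w$ by $r$, so that $A/w$ is scale invariant.

Write $\Box:=\partial_t-\Delta$ for the heat operator along the normal flow. Both $w$ and $H$ solve $\Box f=|A|^2f$. If we define
$$\cl f:=\Box f-2\langle\nabla\log w,\nabla f\rangle,$$
then every smooth function $f$ satisfies
\begin{equation}
\label{eq:L}
\cl\Big(\frac fw\Big)=\frac{\Box f-|A|^2f}{w},\qquad\text{and in particular}\qquad \cl\Big(\frac1w\Big)=-\frac{|A|^2}{w}.
\end{equation}

\begin{rmk}
The capacity of a thin shell of width proportional to $w$ is, to leading order, a multiple of $\int w^{-1}d\mu$. For closed curves, integrating the second identity in \eqref{eq:L} gives the thin-annulus limit of the monotonicity in \cite{ST}. The strict sign in this identity is what drives Lemma \ref{lem:climb} below.
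\end{rmk}

We also need the two-sided ball curvature
$$\kb(p,t):=\sup_{p'\in N_t\setminus\{p\}}\frac{2|\langle p'-p,\nu(p)\rangle|}{|p'-p|^2},$$
which satisfies $|A|\leq\sqrt m\,\kb$. For a space-time point $Y=(p,t)$ we write $P_r(Y):=\overline{B_r(p)}\times[t-r^2,t]$ and
$$\Theta(Y):=(4\pi t)^{-\frac m2}\int_{N_0}e^{-\frac{|p'-p|^2}{4t}}\,d\mu(p').$$

\begin{lem}
\label{lem:basic}
There exist positive constants $C_0$, $t_*$, $T$ and $\ep_1$ such that the following hold for all $\ep\leq\ep_1$.
\begin{enumerate}
\item[(a)] Everywhere on $N$ we have $w\geq\frac12$ and $\kb\leq C_0w$.
\item[(b)] For $t\leq t_*$ we have $|A|\leq C_0$.
\item[(c)] If $Y=(x,z,t)$ satisfies $|\ep z|\leq4a$ and $0<t\leq T+1$, then $\Theta(Y)\leq\Lambda$.
\item[(d)] The set $\{(x,t):0\leq t\leq T,\ u(x,t)\leq4a\}$ lies in a fixed compact set and does not meet $\{t=T\}$.
\end{enumerate}
\end{lem}

\begin{proof}
By construction, $N_0$ has uniformly bounded curvature and area ratios, and nearby points of $N_0$ are joined within $N_0$ by paths of length comparable to their distance. Hence $\kb$ is uniformly bounded at time zero. Also $w\geq\frac12$ at time zero because $|Du|\leq1$, and the maximum principle preserves this. Part (b) follows from $\Box|A|^2\leq2|A|^4$.

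The two-point computation of Andrews \cite{An}, in the form given in \cite{ALM}, shows that $\Box\kb\leq|A|^2\kb$ in the viscosity sense. It needs no sign condition on $H$. It involves only the points at which the supremum defining $\kb$ is achieved, so it applies to our graphs, on which the quotient tends to zero as $p'\to\infty$. For $C$ large, depending on $\ep$, the function
$$C_0w+\theta e^{Ct}(1+|p|^2)$$
is a strict supersolution for each $\theta>0$. It therefore stays above $\kb$. Letting $\theta\downarrow0$ proves (a).

For (d), let $Y=(x,z,t)\in N$ with $\ep z\leq4a$. Huisken's monotonicity formula gives $\Theta(Y)\geq1$. The horizontal end of $N_0$ is at distance at least $a/\ep$ from $(x,z)$, so for bounded $t$ its contribution to $\Theta(Y)$ tends to zero with $\ep$. The rest of $N_0$ lies over a fixed compact subset of $\R^m$, and has bounded area in each horizontal slab of unit height. Its contribution is at most $Ct^{-n/2}$ for $t\geq1$, and tends to zero as $|x|\to\infty$, uniformly for bounded $t$. We obtain (d) by choosing first $T$ large and then $\ep_1$ small.

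Suppose that (c) fails at points $(x_i,z_i,t_i)$ with $\ep_i\to0$. After a vertical translation by $-z_i$, a subsequence of the initial surfaces converges locally smoothly to $M^s\times\R$ for some $|s|\leq4a$. Passing to a further subsequence, there are three cases. If $t_i\to0$ then $\limsup\Theta\leq1$. If $|x_i|\to\infty$ then $\Theta\to0$. Otherwise $\Theta$ converges to a Gaussian area of $M^s\times\R$, which is at most $\la(M^s)<\Lambda$. Each case gives a contradiction.
\end{proof}

We will use the compactness theorem for integral Brakke flows \cite{I}, and the fact that their tangent flows are self-similar for negative times \cite{H1}. We will also use White's regularity theorem \cite{W1}: if smooth flows converge as Brakke flows to a smooth flow of multiplicity one, then they converge smoothly, up to and including the final time.

By (c) and the monotonicity formula, every blow-up limit taken about points of $N$ with $|u|\leq3a$ and $t\leq T$ has
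\begin{equation}
\label{eq:ent}
\text{entropy at most }\Lambda<\la_k<2 .
\end{equation}
Together with (a), this shows that the width controls the local geometry.

\begin{lem}
\label{lem:reg}
There exists $c>0$ with the following property. Suppose $\ep\leq\ep_1$, and $Y\in N$ satisfies $|u|\leq3a$ and $t_*/2\leq t\leq T$. Then $N\cap P_{c/w(Y)}(Y)$ is a single graph of gradient at most $1$ over the tangent plane at $Y$, and on it
$$|\nabla^jA|\leq C_j\,w(Y)^{j+1}\qquad\text{for all }j\geq0 .$$
\end{lem}

\begin{proof}
Take any sequence of such flows and points $Y_i$. Move $Y_i$ to the space-time origin and rescale so that $w(Y_i)=1/i$. Since $w\geq\frac12$ originally, this is a blow-up sequence. By interior estimates, it suffices to show that a subsequence converges smoothly to a plane near $P_1(0)$.

The function $w+i^{-1}(|p|^2+2m(t+4))$ is a supersolution of the heat equation and tends to infinity with $|p|$. Its minimum at time $-4$ is therefore at most its value $(1+8m)/i$ at the origin. This gives a point $p_i$ at time $-4$ with $|p_i|^2\leq1+8m$ and $w\leq(1+8m)/i$.

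By Lemma \ref{lem:basic}(a), the two solutions of the heat equation
$$\frac Ci\big(|p-p_i|^2+2m(t+4)\big)\pm\langle p-p_i,\nu(p_i)\rangle$$
are nonnegative at time $-4$, and so they remain nonnegative. Any limit Brakke flow is thus supported in a fixed hyperplane for $t>-4$. By the constancy theorem, it is an integer multiple of that hyperplane at almost every time. The multiplicity is at most one by \eqref{eq:ent}. It is at least one for $t<0$ by the monotonicity formula, because each flow passes through the origin. White's theorem completes the proof.
\end{proof}

\section{A cylindrical estimate without mean convexity}

Our aim in this section is the following estimate, which we then apply at critical points of $u$.

\begin{thm}
\label{thm:pinch}
For every $\eta>0$ there exists $C_\eta<\infty$ such that, for all sufficiently small $\ep$,
\begin{equation}
\label{eq:pinch}
|A|\leq\frac{|H|}{\sqrt{k+1}}+\eta w+C_\eta
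\end{equation}
at every point of $N$ with $|u|\leq2a$ and $t\leq T$.
\end{thm}

Define
$$S_\pm:=|A|\pm\frac{H}{\sqrt{k+1}},$$
so that \eqref{eq:pinch} is a bound on the smaller of $S_+$ and $S_-$. Note that $|S_\pm|\leq(1+\sqrt m)|A|$. Wherever $A\neq0$, the evolution equation for $|A|^2$ gives
\begin{equation}
\label{eq:S}
\Box S_\pm=|A|^2S_\pm-|A|\,\Big|\nabla\frac{A}{|A|}\Big|^2 .
\end{equation}

We recall from \cite{H2} what happens when the last term vanishes on an open subset of a hypersurface. Then $\nabla A=\omega\otimes A$ with $\omega=d\log|A|$. If $A$ has rank at least two, the Codazzi equations force $\omega=0$. Thus $A$ is parallel, and the hypersurface is locally a round cylinder \cite{La}. If $A$ has rank one, its kernel is a constant subspace of $\R^{m+1}$, and the hypersurface is locally the product of a plane curve with $\R^{m-1}$.

The minimum of two subsolutions need not be a subsolution, so the maximum principle does not apply to $\min S_\pm$. We will instead show that the near-maxima of $S_+/w$ and of $S_-/w$ can be moved to a common scale, where they prove to be incompatible. The next lemma does the moving. It is essential that $R$ does not depend on $\de$.

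\begin{lem}
\label{lem:climb}
Given $q>0$ and $C_1<\infty$, there exists $R<\infty$ with the following property. Consider any translated and rescaled copy of $N$ and $w$. Let $S$ be $S_+$ or $S_-$, and let $0<\de\leq\min\{q/4,1\}$. Suppose that $Y$ is a point of the flow, which is defined throughout $P_R(Y)$, and that
$$w(Y)\geq1,\qquad \frac Sw(Y)\geq q-\de .$$
Suppose also that $S\leq(q+\de)w$ and $|\nabla A|\leq C_1w^2$ on
$$E:=N\cap P_R(Y)\cap\{w\geq1\}.$$
Then there exists $Y'\in E$ with $w(Y')=1$ and $S(Y')\geq q-2\de$.
\end{lem}

\begin{proof}
Take $Y$ to be the origin. The function $\psi:=\sqrt{1+|p|^2}-1-t$ is nonnegative for $t\leq0$, and satisfies $|\nabla\psi|\leq1$ and $|\Box\psi|\leq m+1$. For a constant $\beta\in(0,1]$ to be chosen, let $Y'$ maximise
$$\Psi:=\frac Sw+\de\Big(\frac1w-\beta\psi\Big)$$
over the compact set $E$. Since $\Psi(Y')\geq\Psi(Y)\geq q-\de$, at $Y'$ we have
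$$\frac Sw\geq q-2\de\geq\frac q2\qquad\text{and}\qquad\beta\psi\leq3 .$$
We take $R$ so large that $\psi>3/\beta$ on the parabolic boundary of $P_R(Y)$. Then $Y'$ does not lie on that boundary.

Suppose that $w(Y')>1$. At $Y'$ we have $|A|\geq c_1w$, with $c_1=q/(2+2\sqrt m)$. In particular $\Psi$ is smooth there, with $\nabla\Psi=0$ and $\cl\Psi\geq0$. The first of these conditions reads
$$\frac{S+\de}{w}\,\nabla\log w=\frac{\nabla S}{w}-\de\beta\nabla\psi .$$
It implies that $|\nabla\log w|\leq Cw$, and hence that $|\cl\psi|\leq C_2w$, where $C_2$ depends only on $m$, $q$ and $C_1$. By \eqref{eq:L} and \eqref{eq:S},
$$0\leq\frac{\cl\Psi}{\de}\leq-\frac{|A|^2}{w}+\beta|\cl\psi|\leq(-c_1^2+\beta C_2)\,w .$$
This is a contradiction once we fix $\beta<c_1^2/C_2$. Therefore $w(Y')=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pinch}]
If the theorem fails for some $\eta$, then there are flows $N^i$ with $\ep_i\to0$, and points $Y_i\in N^i$ with $|u|\leq2a$ and $t\leq T$, at which
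$$S_+\geq\eta w+i\qquad\text{and}\qquad S_-\geq\eta w+i .$$
In particular, $|A|$ and $w$ tend to infinity at $Y_i$, and $t\geq t_*$ there for large $i$. Translate each flow vertically so that $Y_i$ lies in $\{z=0\}$. By Lemma \ref{lem:basic}(d), we may assume that $Y_i\to X$ and that $N^i$ converges to an integral Brakke flow.

For rational $r>0$ and large $i$, define
$$q^i_\pm(r):=\sup\Big\{\frac{S_\pm}{w}(Y)\ :\ Y\in N^i\cap P_r(Y_i),\ w(Y)\geq\frac1r\Big\}.$$
These numbers are nondecreasing in $r$. They are at least $\eta$, and they are bounded above by Lemma \ref{lem:basic}(a). After passing to a subsequence, we can define
$$q_\pm:=\lim_{r\downarrow0}\ \lim_{i\to\infty}q^i_\pm(r)\ \geq\ \eta .$$

Choose rational scales $r_l$ with $l\,r_l\to0$, along which the blow-ups of the limit flow at $X$ converge to a tangent flow $\mathcal T$. Let $\tilde N^l$ be the flow $N^{i_l}$, centred at $Y_{i_l}$ and dilated by $1/r_l$. If $i_l\to\infty$ fast enough, then $\tilde N^l\to\mathcal T$ for $t<0$, and there are numbers $\de_l\downarrow0$ such that, for each sign,
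\begin{align}
&S_\pm\leq(q_\pm+\de_l)\,w&&\text{throughout }\tilde N^l\cap P_l(0)\cap\{w\geq1/l\},\label{eq:upper}\\
&S_\pm\geq(q_\pm-\de_l)\,w&&\text{somewhere in }\tilde N^l\cap P_1(0)\cap\{w\geq1\}.\label{eq:lower}
\end{align}
The conclusion of Lemma \ref{lem:reg} is scale invariant. It holds at every point of $\tilde N^l\cap P_l(0)$ once $l$ is large.

\textbf{Claim:} For each sign, $\mathcal T$ contains a round shrinking cylinder $\sqrt{-t}\,\Gamma_\pm$. For all sufficiently negative $t$, the flows $\tilde N^l$ converge smoothly and with multiplicity one near this cylinder, and $S_\pm>0$ on it.

To prove the claim, fix a sign and drop it from the notation. Call a space-time point $Q$ \emph{tight} if it is a limit of points $Q_l\in\tilde N^l$ with $t\leq0$, along which $w\to w_0$ and $S\to qw_0$ for some $w_0\in(0,\infty)$. Lemma \ref{lem:climb}, together with \eqref{eq:upper} and \eqref{eq:lower}, shows that a tight point exists, after passing to a subsequence.

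Let $Q$ be tight. By Lemma \ref{lem:reg}, there exists $c'>0$, independent of $Q$, such that in $P_{c'/w_0}(Q_l)$ the flow $\tilde N^l$ is a single graph on which $S\geq qw_0/2$. These graphs converge smoothly. On them $w$ is bounded below, by Lemma \ref{lem:basic}(a), so \eqref{eq:upper} applies. Thus
$$g_l:=(q+\de_l)\,w-S\geq0,\qquad\Box g_l\geq|A|^2g_l\geq0,\qquad g_l(Q_l)\to0 .$$
By the weak Harnack inequality, $g_l\to0$ in $L^1_{loc}$ at times before that of $Q$. Since $w$ solves a linear parabolic equation with smoothly converging coefficients, $w\to S/q$ locally smoothly there. We draw two conclusions.
\begin{itemize}
\item Every point of the limit graph in the interior of $P_{c'/w_0}(Q)$ is tight, with $w_0$ replaced by the value of $S/q$ at that point.
\item On the limit graph, $\Box S=|A|^2S$. By \eqref{eq:S}, the tensor $A/|A|$ is parallel there.
\end{itemize}

Now $\mathcal T$ is self-similar. By the discussion after \eqref{eq:S}, the limit graph is therefore part of a flow $\sqrt{-t}\,\Gamma$, where $\Gamma$ is either a round cylinder $S^j(\sqrt{2j})\times\R^{m-j}$ with $j\geq2$, or the product of $\R^{m-1}$ with a complete immersed shrinking curve $\gamma$ that is not a line. The curvature $\kappa$ of such a curve satisfies $|\kappa|\leq|x|/2$, and $|\kappa|e^{-|x|^2/4}$ is a positive constant. So $\gamma$ is bounded, and $|\kappa|$ is bounded above and below by positive constants.

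In either case, $S$ is a constant positive multiple of $|A|$ on $\Gamma$, and so it is bounded above and below. We can therefore iterate the first conclusion above. The steps have a definite spatial size, and they can lose as little time as we wish. Smooth shrinkers are real analytic, so we never leave $\sqrt{-t}\,\Gamma$. It follows that every point of $\sqrt{-t}\,\Gamma$ at every earlier time is tight, and that near each such point $\mathcal T$ is a single graph of definite size.

In the second case this forces $\gamma$ to be closed and embedded, and so $\gamma$ is a circle by Abresch and Langer \cite{AL}. The claim is proved.

Write $\Gamma_\pm$ as a rotation of $S^{j_\pm}\times\R^{m-j_\pm}$. By \eqref{eq:ent} we have $\la_{j_\pm}<\la_k$, and so $j_\pm\geq k+1$. On $\Gamma_\pm$ we thus have
$$|H|=\sqrt{j_\pm}\,|A|\geq\sqrt{k+1}\,|A| .$$
Because $S_\pm>0$ on $\Gamma_\pm$, this forces $H>0$ on $\Gamma_+$ and $H<0$ on $\Gamma_-$. The convergence is smooth and of multiplicity one, so the sign of $H$ is well defined in the limit. Hence $\Gamma_+\neq\Gamma_-$, and the two cylinders meet in a set of measure zero. The entropy of $\mathcal T$ is then at least $\la_{j_+}+\la_{j_-}>2$, which contradicts \eqref{eq:ent}.
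\end{proof}

At a critical point of $u$, the estimate bounds the index.

\begin{cor}
\label{cor:index}
Given $\eta>0$, the following holds for all sufficiently small $\ep$. At every point $(x,t)$ with $t\leq T$ where
$$|u|\leq a,\qquad Du=0\qquad\text{and}\qquad|u_t|\geq\eta,$$
the Hessian $D^2u$ has at least $k+2$ eigenvalues of the same strict sign as $u_t$.
\end{cor}

\begin{proof}
Suppose that this fails at points $Y_i$, with $\ep_i\to0$. We may assume that $u_t\geq\eta$ at each of them, since the other case is identical with $A$ replaced by $-A$. By \eqref{eq:dict} we have $H\geq\eta/\ep_i$ at $Y_i$, and so $t\geq t_*$ there for large $i$.

Centre the flows at $Y_i$ and dilate by $1/\ep_i$. The width becomes $\langle\nu,\partial_z\rangle\leq1$, so $\kb\leq C_0$ everywhere. A subsequence therefore converges smoothly to a properly embedded ancient flow on which $\langle\nu,\partial_z\rangle\geq0$. At the origin of this flow, $\nu=\partial_z$ and $H\geq\eta$, and $A$ has at most $k+1$ positive eigenvalues.

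Theorem \ref{thm:pinch}, with its parameter tending to zero, shows that
$$|A|\leq\frac{|H|}{\sqrt{k+1}}$$
everywhere on the limit. At the origin, $H$ is at most the sum of the positive eigenvalues of $A$, so $H\leq\sqrt{k+1}\,|A|$. Hence $S_-=0$ at the origin.

Consider the set of points at time zero where $H>0$ and $S_-=0$. Near any such point we have $S_-\leq0$. By \eqref{eq:S} and the strong maximum principle, $S_-$ vanishes in a backwards neighbourhood, and $A/|A|$ is parallel there. The rank of $A$ is at least two, because $H^2=(k+1)|A|^2$, so $A$ itself is parallel.

Our set is therefore open, and $H$ is locally constant on it. It follows that it contains the whole connected component through the origin. That component is complete with parallel nonzero $A$, so it is a round cylinder. But a round cylinder with $\nu=\partial_z$ at one point has $\nu=-\partial_z$ at another, which is a contradiction.
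\end{proof}

\section{The topology of the region between two flows}

We now apply Morse theory to the time function on regions of $\R^{n+1}\times[0,T]$. The following is the classical Morse theory of manifolds with boundary; see, for example, \cite{Lau}.

Let $f(x,t)$ be continuous, and smooth near its zero set, which we assume to be compact. Call a point \emph{critical} if $f=0$ and $Df=0$ there. Suppose that no critical point lies at time $0$ or $T$, and that $f_t\neq0$ and $D^2f$ is invertible at each critical point. Then, up to homotopy, the set $\{f\geq0\}$ is obtained
\begin{itemize}
\item from its slice at time $0$, by attaching one cell for each critical point with $f_t>0$;
\item from its slice at time $T$, by attaching one cell for each critical point with $f_t<0$.
\end{itemize}
In both cases the dimension of the cell is the number of positive eigenvalues of $D^2f$. The remaining critical points have no effect on the homotopy type.

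\begin{proof}[Proof of Theorem \ref{thm:main}]
We first reduce to the case $\la(M)<\la_k$, as in \cite{CMS}. The conclusion is invariant under isotopy. The entropy of a closed hypersurface is attained \cite[Lemma 7.7]{CM}, so flowing for a short time decreases it strictly unless $M$ is a shrinker. A closed shrinker that is not round has arbitrarily small perturbations of strictly smaller entropy \cite[Theorem 0.12]{CM}. A round sphere already has entropy $\la_n<\la_k$.

Set $\eta:=a/(8T)$, and fix $\ep$ so small that Lemma \ref{lem:basic} and Corollary \ref{cor:index} apply. According to whether $Z$ is $M$, $\overline\Omega$ or $\R^{n+1}\setminus\Omega$, let $g$ be $|u|$, $u$ or $-u$. Define
$$W':=\Big\{g\leq\frac a4+\eta t\Big\}\ \subset\ W:=\Big\{g\leq\frac{3a}4-\eta t\Big\}\ \subset\ \R^{n+1}\times[0,T].$$
The lateral boundaries of both regions are compact. They lie in $\{a/4\leq|u|\leq3a/4\}$, where $g=\pm u$ is smooth.

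At time zero, $u=d$ wherever $|u|\leq a$. So $Z\times\{0\}$ lies in $W'$ and is a deformation retract of the initial slice of $W$. By Lemma \ref{lem:basic}(d), the slice of $W'$ at time $T$ is either empty or all of $\R^{n+1}$.

We can arrange the nondegeneracy required above. To do so, add to $u$ a small generic affine function of $x$, cut off outside a large ball. By Sard's theorem, zero is then a regular value of $(f,Df)$ for each of the defining functions $f$ below. The properties in the previous paragraph survive this perturbation. By compactness, so does the conclusion of Corollary \ref{cor:index} on the lateral boundaries.

For $W$ we take $f=\frac{3a}4-\eta t-g$ and work forwards from time zero. At a critical point with $f_t>0$ we have $g_t<-\eta$. By Corollary \ref{cor:index}, the matrix $D^2f=-D^2g$ has at least $k+2$ positive eigenvalues there. Thus $W$ is obtained from $Z$ by attaching cells of dimension at least $k+2$. The inclusion $Z\to W$ therefore induces isomorphisms on $\pi_i$ and $H_i$ for $i\leq k$.

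For $W'$ we take $f=\frac a4+\eta t-g$ and work backwards from time $T$. At a critical point with $f_t<0$ we have $g_t>\eta$. So $D^2f$ has at least $k+2$ negative eigenvalues there, and hence at most $(n+1)-(k+2)$ positive ones. Thus $W'$ is homotopy equivalent to a finite complex $K$ of dimension at most $n-k-1$.

The inclusion $Z\to W$ factors through $W'\simeq K$. The resulting map $Z\to K$ is therefore split injective on $\pi_i$ and $H_i$ for $i\leq k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
For $n\leq4$ the theorem is contained in \cite{CMS}, so assume that $n\geq5$. When $k=n-1$, the complex $K$ of Theorem \ref{thm:main} is a finite set. Hence both $M$ and $\overline\Omega$ are $(n-1)$-connected. The complement of $\overline\Omega$ is connected, so Alexander duality gives $H_i(\overline\Omega)=0$ for $i\geq n$.

Thus $\overline\Omega$ is a compact contractible manifold of dimension at least six, with simply connected boundary. By Smale's $h$-cobordism theorem \cite[\S9]{Mi}, it is diffeomorphic to a closed ball. By the disc theorem \cite{Pa}, an ambient isotopy carries it to a round ball.
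\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hom}]
Let $k:=\max\{i,n-i\}$, so that $n-k\leq i\leq k$. If $\la(M)\leq\la_k$, then Theorem \ref{thm:main} embeds $H_i(M;G)$ into $H_i(K;G)$. The latter vanishes because $\dim K<i$. This proves the inequality.

For sharpness, let $M_\rho$ be the boundary of the $\rho$-neighbourhood of a round unit sphere $S^{n-k}\subset\R^{n+1}$. For $\rho<1$ it is diffeomorphic to $S^k\times S^{n-k}$, and so has nontrivial homology in degree $i$. Now let $\rho\downarrow0$. At scales comparable to $\rho$, or smaller, the Gaussian areas of $M_\rho$ approach those of a round cylinder $S^k\times\R^{n-k}$. At scales much larger than $\rho$ they tend to zero. Hence $\la(M_\rho)\to\la_k$.
\end{proof}

\end{document}
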